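\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\cS{\mathcal{S}}
\def\cC{\mathcal{C}}
\def\cO{\mathcal{O}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Continuity of Lyapunov Exponents along Analytic Families]
{Continuity of Lyapunov Exponents along Analytic Families of Cocycles in Arbitrary Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all Lyapunov exponents are continuous along analytic families of fiber-bunched $GL(d,\R)$-valued cocycles over a subshift of finite type, for every $d$ and any finite number of parameters. Over uniformly or non-uniformly expanding maps the same holds for all H\"older cocycles, with no bunching. No irreducibility or simplicity is assumed.
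\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be an ergodic invertible transformation of a probability space $(X,\mu)$. A measurable map $A\colon X\to GL(d,\C)$ with $\log\|A^{\pm1}\|\in L^1(\mu)$ generates a \emph{linear cocycle}
\[
A^n(x)=A(f^{n-1}x)\cdots A(fx)A(x).
\]
By the theorem of Oseledets, the singular values of $A^n(x)$ grow almost surely at constant exponential rates $\lambda_1\ge\dots\ge\lambda_d$, the \emph{Lyapunov exponents}. These numbers govern the stability of orbits in smooth dynamics and the decay of eigenfunctions in spectral theory. A basic problem is to decide when they depend continuously on $A$.

Over a hyperbolic base, two theorems give continuity with no irreducibility assumption. Backes, Brown and Butler \cite{BBB} proved Viana's conjecture \cite[Section 10.6]{V2} that it holds for fiber-bunched cocycles with $d=2$. Avila, Eskin and Viana \cite{AEV} proved it for every $d$ when the matrices are independent. This leaves the case where $d\geq3$ and the matrices depend on the whole orbit, as well as the H\"older cocycles that are not fiber-bunched.

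In applications a cocycle often depends analytically on finitely many parameters, such as an energy, a coupling constant or the entries of a representation. We prove continuity for such families (see Sections \ref{sec:def} and \ref{sec:cor} for definitions).

\begin{theorem}\label{thm:one}
Let $\mu$ be the equilibrium state of a H\"older potential on a transitive subshift of finite type. For every $d$, all Lyapunov exponents are continuous along every real-analytic family $(A_t)_{t\in T}$, $T\subset\R^m$ open, of fiber-bunched $GL(d,\R)$-valued cocycles.
\end{theorem}

When the base is expanding, bunching is not needed at all.

\begin{theorem}\label{thm:two}
Let $\mu$ be the equilibrium state of a H\"older potential for an expanding map of a closed connected manifold. For every $d$, all Lyapunov exponents are continuous along every real-analytic family of H\"older $GL(d,\R)$-valued cocycles.
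\end{theorem}

To our knowledge Theorem \ref{thm:two} is new even for $d=2$. It shows that the exponents of a Schr\"odinger operator over the doubling map, with an arbitrary H\"older potential and on a strip of any width, are jointly continuous in the energy and the coupling constant. Our main result, Theorem \ref{mainthm}, goes further. It allows countable alphabets, and hence non-uniformly expanding maps. It requires only a measurable product structure of $\mu$. For two-sided shifts, it replaces fiber bunching by an inequality between the exponents at the one parameter under consideration.

We do not prove continuity under arbitrary perturbations, and we keep the measure fixed. So our theorem does not contain those of \cite{BBB} and \cite{AEV}, although it gives a short proof of the latter for finitely many matrices with fixed weights.

Some restriction on the perturbation is unavoidable. In the $C^0$ topology discontinuity is typical away from uniform hyperbolicity and zero exponents, by the theorem of Bochi and Ma\~n\'e \cite{Boc}. Bocker and Viana \cite{BocV}, and then Butler \cite{But}, found discontinuities in the H\"older topology. The example in \cite{BocV} uses only locally constant cocycles, while our theorem gives continuity on each finite-dimensional space of those. Some assumption on the base is also needed: over almost periodic systems the exponent can be discontinuous in the energy \cite{Joh}.

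The proofs in \cite{BBB,AEV} use couplings and Margulis functions to keep mass away from a slowly growing subspace. Our proof is different. We construct a seminorm, given by holomorphic functions of the parameter, whose kernel at the given parameter consists of the vectors that grow slowly for almost every future. We then show, by induction on the dimension of an analytic subset $Z$ of the parameter space, that this seminorm grows at almost the top rate for parameters in $Z$. Let $Z'\subset Z$ be the set where the seminorm degenerates, and let $t$ be at distance $e^{-\ell}$ from $Z'$. For times of order $\ell$, the cocycle at $t$ is described by its Taylor expansion at a point of $Z'$. This expansion is again a cocycle, so the inductive hypothesis applies to it. By the \L{}ojasiewicz inequality the degeneration costs only a factor $e^{O(\ell)}$, and so the estimate can be iterated.

Several ingredients come from earlier work. The role of non-random slow subspaces goes back to Furstenberg and Kifer \cite{FK} and Hennion \cite{Hen}, and Bonatti, Eskin and Wilkinson \cite{BEW} obtain continuity by factoring out a slow subspace that persists under perturbation. Ledrappier and Young \cite{LY} studied a perturbation of size $e^{-\ell}$ on time scales of order $\ell$. We use holonomies as in \cite{BV,V1,BBB}, and cones in Lyapunov norms as in \cite{Rue,Kal}. Among other continuity results, Bocker and Viana \cite{BocV} and Malheiro and Viana \cite{MV} treated Bernoulli and Markov products for $d=2$. Viana and Yang \cite{VY} and Freijo and Marin \cite{FM} studied two-dimensional cocycles with one holonomy. Duarte, Klein and Poletti \cite{DKP} proved H\"older continuity at typical fiber-bunched cocycles, and Barrientos \cite{Bar} proved pointwise H\"older continuity of a simple top exponent for independent matrices.

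\section{Definitions and statement of main theorem}\label{sec:def}

\subsection{Markov shifts}
Let $\cS$ be a finite or countable alphabet with a prescribed set of allowed transitions. Let $\Sigma\subset\cS^\Z$ be the set of admissible sequences and $f$ the left shift. For $\theta\in(0,1)$ put $d_\theta(x,y)=\theta^n$, where $n$ is the largest integer such that $x_j=y_j$ for $|j|<n$.

The \emph{past} of $x$ is $x^-=(x_j)_{j\le0}$ and its \emph{future} is $x^+=(x_j)_{j\ge0}$. If a past $a$ and a future $b$ satisfy $a_0=b_0$, then $[a,b]$ is the point with this past and this future. If $w=w_1\dots w_n$ is a word and $a_0w$ is admissible, then $aw$ is the past obtained by appending $w$ to $a$, with $w_n$ in position $0$.

\subsection{Stable and unstable holonomies}
Suppose $\cS$ is finite and $A$ is continuous. A \emph{stable holonomy} for $A$ is a continuous map $(x,y)\mapsto H^s_{xy}\in GL(d,\C)$, defined when $x^+=y^+$, such that
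\[
H^s_{yz}H^s_{xy}=H^s_{xz},\qquad H^s_{fx,fy}A(x)=A(y)H^s_{xy}.
\]
An \emph{unstable holonomy} $H^u_{xy}$ is defined when $x^-=y^-$. It is continuous, obeys the same composition rule, and satisfies $H^u_{xy}A(f^{-1}x)=A(f^{-1}y)H^u_{f^{-1}x,f^{-1}y}$.

\subsection{Product structure of measures}
Let $\mu$ be an ergodic $f$-invariant probability measure that is positive on nonempty cylinders. Let $\mu^\pm$ be its images under $x\mapsto x^\pm$. We say that $\mu$ has \emph{local product structure} if, on each set $\{x_0=i\}$, it is equivalent to $\mu^-\times\mu^+$. The density need not be continuous or bounded. Markov measures and equilibrium states of H\"older potentials \cite{Bow} are examples.

For almost every past $a$, the conditional law $\mu_a$ of the future is then equivalent to the restriction of $\mu^+$ to $\{b_0=a_0\}$. We also use the following fact. Let $iw$ be an admissible word with last letter $j$.
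\begin{equation}\label{eq:null}
\text{If }\mu^+(\mathcal N)=0,\text{ then }\mu^+\{b: b_0=j,\ iwb_1b_2\ldots\in\mathcal N\}=0 .
\end{equation}
Indeed, the product of this set with the set of pasts ending in $iw$ lies in the null set $f^{|w|}\{x:x^+\in\mathcal N\}$.

\subsection{Main theorem}
Let $D\subset\C^m$ be an open ball centered at $0$. An \emph{analytic family} is a map $(t,x)\mapsto A_t(x)\in GL(d,\C)$ on $D\times\Sigma$ that is holomorphic in $t$ and satisfies one of the following conditions, with constants independent of $t$. We write $\lambda_j(t)$ for the exponents of $A_t$ with respect to $\mu$.

\begin{itemize}
\item[(A)] \emph{One-sided H\"older.} $A_t(x)$ depends only on $x^-$. There are $\theta\in(0,1)$ and $K\colon\cS\to[0,\infty)$ with $\int K(x_0)\,d\mu<\infty$ such that
\[
\|A_t(x)^{\pm1}\|\le e^{K(x_0)},\qquad \|A_t(x)-A_t(y)\|\le e^{K(x_0)}\theta^n
\]
whenever $x_j=y_j$ for $-n\le j\le 0$. The mirror condition, with $x^+$ in place of $x^-$, is also allowed.
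\item[(B)] \emph{Non-uniformly bunched.} $\|A_t(x)^{\pm1}\|\le C$, $\|A_t(x)-A_t(y)\|\le Cd_\theta(x,y)$, and
\[
\lambda_1(0)-\lambda_d(0)<\log(1/\theta).
\]
\item[(C)] \emph{With holonomies.} $\cS$ is finite, $A_t$ has stable and unstable holonomies, and $t\mapsto(A_t,H^s_t,H^u_t)$ is holomorphic for the uniform norms.
\end{itemize}

\begin{theorem}\label{mainthm}
Let $\mu$ have local product structure and let $(A_t)$ be an analytic family satisfying {\rm(A)}, {\rm(B)} or {\rm(C)}. Then $\lambda_j(t)\to\lambda_j(0)$ as $t\to0$, for every $1\le j\le d$.
\end{theorem}

Class (C) consists of the cocycles considered in \cite{BBB}, now in any dimension. A real-analytic map into a Banach space extends holomorphically to a complex ball around each point, so the theorem applies to real-analytic families. We shall shrink $D$ freely.

\section{Corollaries}\label{sec:cor}

Suppose $\cS$ is finite, and let $C^\alpha$ be the Banach space of matrix functions that are $\alpha$-H\"older for $d_\theta$. A cocycle $A\in C^\alpha$ is \emph{fiber-bunched} if for some $N$ we have $\|A^N(x)\|\,\|A^N(x)^{-1}\|\,\theta^{N\alpha}<1$ for all $x$.

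\begin{corollary}\label{cor:bunched}
Let $\mu$ have local product structure and let $t\mapsto A_t\in C^\alpha$ be a real-analytic family of cocycles. All Lyapunov exponents are continuous at every parameter where $\lambda_1-\lambda_d<\alpha\log(1/\theta)$. This includes every parameter where $A_t$ is fiber-bunched.
\end{corollary}

\begin{proof}
Since $d_\theta^\alpha=d_{\theta^\alpha}$, the holomorphic extension of the family satisfies (B) with $\theta^\alpha$ in place of $\theta$. Fiber bunching implies the inequality, because $N(\lambda_1-\lambda_d)\le\int\log\big(\|A^N\|\,\|(A^N)^{-1}\|\big)\,d\mu$.
\end{proof}

This proves Theorem \ref{thm:one}. By means of a Markov partition \cite{Bow}, the corollary also holds for equilibrium states of a transitive Anosov diffeomorphism, with $\theta$ any exponential rate at which stable and unstable vectors are uniformly contracted in the future and in the past, respectively.

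Now let $g$ be a Lipschitz map of a compact metric space and $\nu$ an ergodic measure. We say that $\nu$ has an \emph{expanding induced map} if there are a closed set $Y$, integers $\tau_i\geq1$, and maps $h_i\colon Y\to Y$, $i\in\cS$, with the following properties.
\begin{itemize}
\item The $h_i$ are $\theta$-Lipschitz for some $\theta<1$, and $g^{\tau_i}\circ h_i$ is the identity.
\item Let $\pi(b)$ be the point of $\bigcap_n h_{b_0}\cdots h_{b_n}(Y)$. There is a measure $\mu$ on $\cS^\Z$ with local product structure and $\int\tau_{x_0}\,d\mu<\infty$ such that $\nu$ is proportional to $\sum_i\sum_{0\le j<\tau_i}g^j_*\pi_*(\mu^+|_{\{b_0=i\}})$.
\end{itemize}
This is the structure of a Young tower. It is present, for example, for the absolutely continuous probability measures of Collet--Eckmann quadratic maps and of intermittent circle maps \cite{Y1,Y2}.

\begin{corollary}\label{cor:expanding}
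Suppose that $\nu$ has an expanding induced map, or that $g$ and $\nu$ are as in Theorem \ref{thm:two}. Then all Lyapunov exponents are continuous along every real-analytic family of $\alpha$-H\"older cocycles over $(g,\nu)$.
\end{corollary}

\begin{proof}
In the second case a Markov partition gives a H\"older semiconjugacy from a one-sided subshift of finite type, which maps an equilibrium state to $\nu$. The lifted family satisfies (A).

In the first case put $B_t(x)=A_t^{\tau_{x_0}}(\pi x^+)$. If $x_j=y_j$ for $0\le j\le n$, then $\pi x^+$ and $\pi y^+$ are at distance $O(\theta^n)$. Since $g$ is Lipschitz, $\|B_t(x)-B_t(y)\|\le e^{C\tau_{x_0}}\theta^{\alpha n}$. So $B_t$ satisfies (A) with $K(i)=C\tau_i$. Its exponents are those of $A_t$ multiplied by $\int\tau_{x_0}\,d\mu$.
\end{proof}

\begin{corollary}
Let $(g,\nu)$ be as in Corollary \ref{cor:expanding} and let $V$ be a H\"older function with values in the $k\times k$ matrices. The $2k$ Lyapunov exponents of the Schr\"odinger cocycle
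\[
\begin{pmatrix}EI-sV(x)&-I\\ I&0\end{pmatrix}
\]
are continuous functions of $(E,s)\in\C^2$.
\end{corollary}

\section{Preliminary Results}\label{sec:prelim}

We call a family \emph{adapted} if $A_t(x)$ depends only on $x^-$ and one of the following holds.
\begin{itemize}
\item \emph{H\"older case:} the family satisfies (A).
\item \emph{Holonomy case:} $\cS$ is finite, $A_t$ has a stable holonomy, and $t\mapsto(A_t,H^s_t)$ is holomorphic near $\overline D$ for the uniform norms.
\end{itemize}
In the holonomy case $\|A_t^{\pm1}\|\le e^K$ with $K$ constant. If $x^-=a$ and $x_1\dots x_n=w$, we write $A_t^w(a)=A_t^n(x)$.

In this section $(A_t)$ is adapted and $\lambda:=\lambda_1(0)>\lambda_2:=\lambda_2(0)$. We fix $\lambda_*\in(\lambda_2,\lambda)$.

\subsection{Nilpotent parameters}
A \emph{nilpotent tuple} is a tuple $S=(S_1,\dots,S_m)$ of commuting nilpotent operators on a nonzero finite-dimensional Hermitian space $W$. For a holomorphic matrix function $G$ on $D$, possibly rectangular, put
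\[
G(t+S)=\sum_{\alpha}\frac{\partial^\alpha G(t)}{\alpha!}\otimes S^\alpha .
\]
The sum over multi-indices $\alpha$ is finite. This operation respects products. By the Cauchy estimates there is $C_S\geq 1$ with
\begin{equation}\label{eq:cauchy}
\|G(t+S)\|\le C_S\sup_D\|G\|\qquad\text{for }t\in\tfrac12D .
\end{equation}

Let $W_0=\bigcap_i\ker S_i$. The map $G(t+S)$ commutes with the operators $I\otimes S_i$, and on vectors whose second factor lies in $W_0$ it acts as $G(t)\otimes I$. Call a subspace of $\C^d\otimes W$ \emph{$S$-invariant} if it is invariant under all $I\otimes S_i$. By nilpotency,
\begin{equation}\label{eq:socle}
\text{a nonzero $S$-invariant subspace contains a nonzero vector of }\C^d\otimes W_0 .
\end{equation}

In particular we obtain cocycles $A_{t+S}$ on $\C^d\otimes W$. In a suitable basis of $W$ they are block triangular with diagonal blocks $A_t$, so their exponents are those of $A_t$, each repeated $\dim W$ times. In the H\"older case $A_{t+S}$ satisfies the bounds in (A), with $K$ increased by a constant. In the holonomy case it has the stable holonomy $H^s_{t+S}$.

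The next lemma expresses the value of $G$ at $t$ through a nilpotent parameter at a nearby point $t'$.

\begin{lemma}\label{lem:taylor}
For each $N\geq1$ there are a nilpotent tuple $S'$ on a space $W'$, vectors $y(h)\in W'$ with $|y(h)|\ge1$, and a constant $C$ with the following property. If $G$ is holomorphic on $\frac12D$, $t,t'\in\frac14D$ and $h=t-t'$, then
\[
\big|G(t'+S')(u\otimes y(h))-G(t)u\otimes y(h)\big|\le C|h|^N|u|\sup_{\frac12D}\|G\| .
\]
\end{lemma}

\begin{proof}
Let $W'$ be the space of arrays $(y_\beta)_{|\beta|<N}$. Let $(S_i'y)_\beta=y_{\beta+e_i}$, read as $0$ when $|\beta|=N-1$, and let $y(h)_\beta=h^\beta$. The $\beta$-component of $G(t'+S')(u\otimes y(h))$ is
\[
h^\beta\sum_{|\alpha|<N-|\beta|}\frac{\partial^\alpha G(t')}{\alpha!}h^\alpha u .
\]
By Taylor's formula this equals $h^\beta G(t)u+O(|h|^N|u|\sup\|G\|)$.
\end{proof}

If $G(t)=\Phi(t+S)$, then $G(t'+S')=\Phi(t'+\widetilde S)$, where $\widetilde S=S\otimes I+I\otimes S'$ is again a nilpotent tuple.

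\subsection{Slow vectors}\label{sec:slow}
Fix a nilpotent tuple $S$ and write $A_S=A_{0+S}$. For every $y\in\Sigma$ define the space of \emph{slow vectors}
\[
F_S(y)=\Big\{v:\limsup_{n\to\infty}\tfrac1n\log|A_S^n(y)v|<\lambda_*\Big\}.
\]
It is $S$-invariant. For almost every $x$ we have $\C^d\otimes W=E_S(x)\oplus F_S(x)$, where $E_S(x)$ is the Oseledets space of the exponent $\lambda$. When $W=\C$ we write $E$ and $F$; then $E$ is a line.

We recall the Lyapunov norms \cite{BP}. Take $\eta>0$ with $\lambda_2+3\eta<\lambda_*<\lambda-3\eta$ and, in the H\"older case, $2\eta<\log(1/\theta)$. There are measurable Hermitian norms on $E_S(x)$ and $F_S(x)$ such that $A_S$ expands $E_S$ by at least $e^{\lambda-\eta}$ and $F_S$ by at most $e^{\lambda_2+\eta}$. The norm $|v|_x=\max(|v^E|_x,|v^F|_x)$ differs from the standard one by at most a factor $R(x)$, where $R(f^{\pm1}x)\le e^\eta R(x)$. Put
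\[
\cC_\gamma(x)=\{v:|v^F|_x<\gamma|v^E|_x\}.
\]
By the triangle inequality there are $\delta>0$ and $\gamma<1$ such that every matrix $B$ with $\|B-A_S(x)\|\le\delta R(x)^{-2}$ satisfies
\begin{equation}\label{eq:cones}
\begin{gathered}
B\,\cC_1(x)\subset\cC_\gamma(fx),\qquad |Bv|_{fx}\ge e^{\lambda-2\eta}|v|_x\ \text{ if }v\in\cC_1(x),\\
|Bv|_{fx}\le e^{\lambda_2+2\eta}|v|_x\ \text{ if }Bv\notin\cC_1(fx).
\end{gathered}
\end{equation}
In the H\"older case $K(x_j)=o(j)$ almost surely. So for almost every $x$ there is an integer $L(x)$ such that
\begin{equation}\label{eq:tolerance}
\|A_S(f^jy)-A_S(f^jx)\|\le\delta R(f^jx)^{-2}
\end{equation}
in each of two situations: when $y^+=x^+$ and $j\ge L(x)$, and when $y_i=x_i$ for all $i\ge-L(x)$ and $j\ge0$.

\begin{lemma}\label{lem:closed}
For $\mu^+$-almost every future $b$, the set of pairs $(a,v)$ with $a_0=b_0$ and $v\in F_S([a,b])$ is closed.
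\end{lemma}

\begin{proof}
In the holonomy case, $F_S(y)=H^s_{S,xy}F_S(x)$ whenever $x^+=y^+$, and the holonomy is continuous.

In the H\"older case let $b=x^+$ for a typical $x$, and let $y=[a,b]$. We use \eqref{eq:cones} and \eqref{eq:tolerance}. If $A_S^j(y)v\in\cC_1(f^jx)$ for some $j\ge L(x)$, then $v$ grows at rate at least $\lambda-3\eta$. Otherwise it grows at rate at most $\lambda_2+3\eta$. So $v\in F_S(y)$ if and only if $A_S^j(y)v\notin\cC_1(f^jx)$ for all $j\ge L(x)$. This is a closed condition on $(a,v)$.
\end{proof}

\subsection{A holomorphic covector}
The Oseledets spaces need not depend analytically on $t$. We replace them by objects attached to a periodic orbit.

\begin{proposition}\label{prop:periodic}
After shrinking $D$, there are a periodic past $q=\cdots ppp$, a nonvanishing holomorphic function $\rho_t$, a nonvanishing holomorphic vector $e_t$, and holomorphic covectors $c_t(a)$ with the following properties. The covectors are defined for all pasts $a$ with $a_0=q_0$, and are bounded uniformly in $t$ and $a$.
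\begin{enumerate}
\item $\rho_t^{-n}A_t^{p^n}(a)\to e_t\,c_t(a)$ as $n\to\infty$, uniformly in $t$.
\item $c_0(x^-)$ does not vanish on $E(x)$, for a set of $x$ of positive measure.
\item $e_0\notin F([q,b])$, for a set of futures $b$ of positive measure.
\end{enumerate}
\end{proposition}

\begin{proof}
We use Section \ref{sec:slow} with $W=\C$. Take $\gamma<\gamma'<\gamma''<1$. Choose a set $\Lambda_0$ of positive measure on which the splitting and the Lyapunov norms are almost constant. Fix $x^*\in\Lambda_0$ and put $\cC'=\cC_{\gamma'}(x^*)$ and $\cC=\cC_{\gamma''}(x^*)$. We can arrange that
\[
H\cC_\gamma(x)\subset\cC',\qquad H\cC'\subset\cC,\qquad H\cC\subset\cC_1(x)
\]
for all $x\in\Lambda_0$ and all matrices $H$ close enough to the identity.

Take $L$ large. Let $\mathcal P$ be the set of pasts that end with a given word of length $L+1$, chosen so that $\Lambda=\{x\in\Lambda_0:x^-\in\mathcal P\}$ has positive measure. In the H\"older case we also include the requirement $L(x)\le L$ in the definition of $\Lambda$. We claim that for $x\in\Lambda$, $a\in\mathcal P$ and $y=[a,x^+]$,
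\begin{equation}\label{eq:shadow}
\cC\cap F(y)=\emptyset,\qquad A_0^n(y)\,\cC\subset\cC'\quad\text{if }n\ge1\text{ and }f^nx\in\Lambda .
\end{equation}
In the H\"older case this follows from \eqref{eq:cones} and \eqref{eq:tolerance}. In the holonomy case $A_0^n(y)=H^s_{f^nx,f^ny}A_0^n(x)H^s_{yx}$, and both holonomies are close to the identity when $L$ is large.

By Poincar\'e recurrence there are $\tau\geq1$ and $x\in\Lambda\cap f^{-\tau}\Lambda$. Let $p=x_1\dots x_\tau$. If $a\in\mathcal P$, then $ap\in\mathcal P$ and $A_0^p(a)\,\cC\subset\cC'$. In particular $q\in\mathcal P$. Put $M_t=A_t^p(q)$.

The projectivization of $\cC$ is a ball in $\C^{d-1}$, and $M_0$ maps it holomorphically into a relatively compact subset. Such a map is a strict contraction of a suitable metric \cite{EH}, so it has an attracting fixed point that attracts the whole ball. Hence $M_0$ has a simple eigenvalue $\rho_0$ of strictly largest modulus, with an eigenvector $e_0\in\cC$. Its left eigenvector $\xi_0$ does not vanish on $\cC$. Now (3) follows from \eqref{eq:shadow} with $a=q$.

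For small $t$ the eigenvalue and the eigenvectors continue holomorphically to $\rho_t$, $e_t$ and $\xi_t$, with $\xi_te_t=1$. The matrix $N_t=M_t/\rho_t$ satisfies $N_t^n\to e_t\xi_t$ uniformly. Put $P_n=\rho_t^{-n}A_t^{p^n}(a)$.

In the H\"older case $P_{n+1}=(N_t+B_n)P_n$, with $\|B_n\|\le C\theta^n$ uniformly in $t$ and $a$. Thus
\[
P_n=N_t^n+\sum_{j<n}N_t^{n-1-j}B_jP_j .
\]
By Gronwall's inequality $P_n$ is uniformly bounded. So it converges uniformly to $e_tc_t(a)$, where $c_t(a)=\xi_t+\sum_j\xi_tB_jP_j$. This is (1). For (2), let $t=0$, $x\in\Lambda$, $a=x^-$ and $0\ne v\in E(x)$. All the vectors $v_n=P_nv$ lie in $\cC'$, where $|v_n|\le C|\xi_0v_n|$. Hence $\xi_0v_{n+1}=(1+O(\theta^n))\,\xi_0v_n$. None of these numbers is zero, so their limit $c_0(a)v$ is not zero.

In the holonomy case let $z$ be the periodic point with past $q$, and let $y=[a,z^+]$. Then
\[
P_n=H^s_{t,\,z,f^{n\tau}y}\,N_t^n\,H^s_{t,\,y,z},
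\]
and the first factor tends to the identity uniformly in $t$. So (1) holds with $c_t(a)=\xi_tH^s_{t,y,z}$. If $a=x^-$ with $x\in\Lambda$, then $H^s_{0,y,z}$ is close to the identity and maps $E(x)\setminus\{0\}\subset\cC'$ into $\cC$. This gives (2).
\end{proof}

\subsection{The seminorms}
Let $x\in\Sigma$ and let $w$ be a word, possibly empty, such that $x_0w$ is admissible and ends with $q_0$. Put
\[
c_t^w(x)=\omega\, c_t(x^-w)A_t^w(x^-),
\]
where the constant $\omega>0$ depends only on $x_0$ and $w$, and is so small that $\|c_t^w(x)\|\le1$ on $D$. For other words put $c_t^w(x)=0$. These covectors depend only on $x^-$. By construction,
\begin{equation}\label{eq:pullback}
c_t^w(fx)A_t(x)\text{ is a constant multiple of }c_t^{x_1w}(x).
\end{equation}
For a nilpotent tuple $S$, $t\in\frac12D$ and $u\in\C^d\otimes W$, define
\[
\nu_{t+S}(x,u)=\sup_w|c^w_{t+S}(x)u| ,\qquad U_{t+S}(x)=\{u:\nu_{t+S}(x,u)=0\}.
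\]
By \eqref{eq:cauchy},
\begin{equation}\label{eq:upper}
\nu_{t+S}(x,u)\le C_S\dist(u,U_{t+S}(x)).
\end{equation}
By \eqref{eq:pullback}, $A_{t+S}(x)U_{t+S}(x)\subset U_{t+S}(fx)$. The dimension of $U_{t+S}$ is therefore nondecreasing along orbits, and so it is constant almost everywhere. Hence
\begin{equation}\label{eq:invariant}
A_{t+S}(x)U_{t+S}(x)=U_{t+S}(fx)\quad\text{for almost every }x .
\end{equation}

\section{Reductions in the proof of Theorem \ref{mainthm}}\label{sec:red}

\subsection{Reduction to adapted families}
Suppose first that the mirror form of (A) holds. Let $(\iota x)_j=x_{-j}$. The transposed family $A_t(\iota x)^T$ over the reversed shift depends only on the past. Its products are the transposes of those of $A_t$, so it has the same exponents.

For the other two cases, fix for each letter a future that begins with it. Let $\bar x$ be the point with past $x^-$ and with the future assigned to $x_0$.

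In case (C), put $x'=f^{-1}x$ and
\[
B_t(x)=H^u_{t,x,\bar x}\,A_t(x')\,H^u_{t,\overline{x'},x'}
=A_t(f^{-1}\bar x)\,H^u_{t,\overline{x'},f^{-1}\bar x}.
\]
This depends only on $x^-$. Moreover $B_t(x)=P_t(fx)^{-1}A_t(x)P_t(x)$, where $P_t(x)=A_t(x')H^u_{t,\overline{x'},x'}$. So $B_t$ has the same exponents as $A_t$ and inherits a holomorphic stable holonomy. It is adapted.

\begin{lemma}
Case {\rm(B)} of Theorem \ref{mainthm} follows from case {\rm(A)}.
\end{lemma}

\begin{proof}
We induce on the points whose past is bunched. Let $\chi(B)=\log(\|B\|\,\|B^{-1}\|)$. Choose $N$ and $\beta$ with $\frac1N\int\chi(A_0^N)\,d\mu<\beta<\log(1/\theta)$. After shrinking $D$, there is a bounded function $\varphi$ of finitely many coordinates such that $\int\varphi\,d\mu<\beta$ and $\varphi\ge\frac1N\chi(A_t^N)$ for all $t$. Recoding $\Sigma$ by longer blocks preserves the hypotheses, so we may assume that $\varphi$ depends only on $x_0$. Averaging over the $N$ ways of cutting an orbit into blocks of length $N$ gives
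\begin{equation}\label{eq:dist}
\chi(A_t^n(x))\le C+\sum_{j=1}^n\varphi(x_j).
\end{equation}
Let
\[
Y=\Big\{x:\sum_{j=-n+1}^0\varphi(x_j)\le\beta n\ \text{ for all }n\ge1\Big\}.
\]
For almost every $x$ the sums $\sum_{j=-n+1}^0(\varphi(x_j)-\beta)$, $n\ge0$, tend to $-\infty$. If they are maximal at $n$, then $f^{-n}x\in Y$. Thus $\mu(Y)>0$.

Membership in $Y$ depends only on the past. For $x\in Y$, whether $f^nx\in Y$ depends only on $x_1\dots x_n$. Take as a new alphabet the first return words $x_0\dots x_\tau$ of positive measure, and allow a transition when one word ends with the first letter of the next. Concatenation, with the word of index $0$ ending at time $0$, maps every admissible sequence into $Y$. It identifies the new Markov shift, modulo null sets, with the first return map to $Y$. A new cylinder at index $0$ is the product of a set of pasts with the set of all futures that can follow them. So the normalized restriction of $\mu$ to $Y$ has local product structure. The length $\tau$ of the word of index $0$ is integrable by Kac's lemma.

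For $x,y\in Y$ with the same past put $H^n_{xy}=A_t^n(f^{-n}y)A_t^n(f^{-n}x)^{-1}$. Then
\[
H^{n+1}_{xy}-H^n_{xy}=H^n_{xy}\,A_t^n(f^{-n}x)\big[A_t(f^{-n-1}y)A_t(f^{-n-1}x)^{-1}-I\big]A_t^n(f^{-n}x)^{-1}.
\]
By \eqref{eq:dist} its norm is at most $C(\theta e^\beta)^n\|H^n_{xy}\|$. Hence $H^n_{xy}$ converges uniformly to a bounded limit $H_{xy}$, holomorphic in $t$, and $\|H-H^n\|\le C(\theta e^\beta)^n$. The limit obeys the two rules of an unstable holonomy for the induced cocycle. With $x'=f^{-\tau}x$, put
\[
B_t(x)=H_{x,\bar x}\,A_t^\tau(x')\,H_{\overline{x'},x'}=A_t^\tau(f^{-\tau}\bar x)\,H_{\overline{x'},f^{-\tau}\bar x}.
\]
This depends only on the past, $\|B_t^{\pm1}\|\le e^{C\tau}$, and the exponents of $B_t$ are $\lambda_j(t)/\mu(Y)$.

Suppose that two points share their last $n+1$ return words. Then they share at least their last $\tau+n$ letters. The factor $A_t^\tau$ differs at the two points by at most $e^{C\tau}\theta^n$. For $1\le k\le n$, comparison with $H^k$ shows that the factor $H$ differs by at most $C(\theta e^\beta)^k+C^k\theta^{n-k}$. Taking $k$ to be a small multiple of $n$ makes this exponentially small in $n$. So $B_t$ satisfies (A), with $K$ a multiple of $\tau$.
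\end{proof}

\subsection{Reduction to a simple top exponent}
Let $s_k(t)=\lambda_1(t)+\dots+\lambda_k(t)$ and $s_0=0$. Since
\[
s_k(t)=\inf_n\frac1n\int\log\|\wedge^kA_t^n\|\,d\mu,
\]
each $s_k$ is upper semicontinuous. The function $s_d=\int\log|\det A_t|\,d\mu$ is continuous.

It suffices to prove that $s_k$ is lower semicontinuous at $0$ whenever $\lambda_k(0)>\lambda_{k+1}(0)$. Indeed, $k\mapsto s_k(0)$ is affine between consecutive indices among these, $0$ and $d$, while $k\mapsto s_k(t)$ is concave. For such a $k$ the family $\wedge^kA_t$ is adapted, and its top exponent at $0$ is simple. We may therefore assume that we are in the setting of Section \ref{sec:prelim}, and we must show that
\begin{equation}\label{eq:goal}
\liminf_{t\to0}\lambda_1(t)\ge\lambda .
\end{equation}

\subsection{Key proposition}
A \emph{past field} is a measurable map $u\colon\Sigma\to\C^d\otimes W$ that depends only on $x^-$.

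\begin{proposition}\label{prop:key}
Let $Z\ni0$ be a germ of complex analytic subset of $\C^m$, let $S$ be a nilpotent tuple, and let $\eps>0$. There is $n_0$ such that the following holds for all $t\in Z$ close enough to $0$, all $n\ge n_0$ and all past fields $u$. Outside a set of measure at most $\eps$,
\begin{equation}\label{eq:key}
\nu_{t+S}\big(f^nx,A^n_{t+S}(x)u(x)\big)\ge e^{(\lambda-\eps)n}\,\nu_{t+S}(x,u(x)).
\end{equation}
\end{proposition}

The neighborhood of $0$ does not depend on $n$ or $u$. By \eqref{eq:pullback}, neither side of \eqref{eq:key} changes if we add to $u(x)$ an element of $U_{t+S}(x)$, and both sides are homogeneous. So we may assume, when convenient, that
\begin{equation}\label{eq:normal}
u(x)\perp U_{t+S}(x)\quad\text{and}\quad |u(x)|\in\{0,1\}.
\end{equation}
Where $u(x)=0$ there is nothing to prove.

\begin{proof}[Proof of \eqref{eq:goal}]
Take $Z=\C^m$ and $W=\C$. By Proposition \ref{prop:periodic}(2) and the Cauchy estimates, there are a constant unit vector $u$, a number $\delta>0$ and a set of measure at least $2\delta$ on which $\nu_t(x,u)\ge\delta$ for all small $t$. Let $\eps<\delta$. For $t$ near $0$ and every $n\ge n_0$, \eqref{eq:key} gives $\|A^n_t(x)\|\ge\delta e^{(\lambda-\eps)n}$ on a set of measure at least $\delta$. Since $\frac1n\log\|A_t^n\|\to\lambda_1(t)$ in measure, $\lambda_1(t)\ge\lambda-\eps$.
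\end{proof}

We prove Proposition \ref{prop:key} by induction on $\dim Z$, for all nilpotent tuples at once. The tuples are needed for the induction, although only $W=\C$ was used above.

\section{Case 1: $Z$ is a point}\label{sec:case1}

Here $t=0$. We fix $S$ and write $\nu_S$ and $U_S$ for the seminorm and its kernel. For a past $a$ let
\[
V(a)=\{u: u\in F_S([a,b])\text{ for $\mu^+$-almost every $b$ with }b_0=a_0\}.
\]
This subspace is $S$-invariant. By \eqref{eq:null}, $A_S^w(a)V(a)\subset V(aw)$ for every past $a$ and every word $w$ that can follow it.

\begin{lemma}\label{lem:kernel}
For almost every $x$ we have $U_S(x)=V(x^-)\subset F_S(x)$.
\end{lemma}

\begin{proof}
We first show that $V(x^-)\subset U_S(x)$. Since $A_S^w(a)V(a)\subset V(aw)$, it is enough to show that $c_S(a)u=0$ whenever $a_0=q_0$ and $u\in V(a)$. The operator $\rho_S^{-n}$ is a polynomial in $S$, so
\[
u_n:=(I\otimes\rho_S^{-n})A_S^{p^n}(a)u\in V(ap^n).
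\]
By Proposition \ref{prop:periodic}(1) and \eqref{eq:cauchy}, $u_n$ converges to $u_\infty=e_Sc_S(a)u$. Also $ap^n\to q$. By Lemma \ref{lem:closed}, $u_\infty\in F_S([q,b])$ for almost every $b$. Choose such a $b$ that also satisfies Proposition \ref{prop:periodic}(3).

The subspace $\{v\in W:e_Sv\in F_S([q,b])\}$ is invariant under each $S_i$. If it were nonzero, it would contain a nonzero $v\in W_0$. Then $e_Sv=e_0\otimes v$ would be slow at $[q,b]$. Its iterates are $A_0^n([q,b])e_0\otimes v$, so this contradicts the choice of $b$. The subspace is therefore zero, and $c_S(a)u=0$.

Next we show that $U_S\subset F_S$. The bundle $U_S\cap E_S$ is invariant under the cocycle by \eqref{eq:invariant}, and its fibers are $S$-invariant. Suppose that it is nonzero. By \eqref{eq:socle}, for almost every $x$ it contains a nonzero vector of
\[
E_S(x)\cap(\C^d\otimes W_0)=E(x)\otimes W_0 .
\]
If $x_0=q_0$, this forces $c_0(x^-)$ to vanish on the line $E(x)$, contrary to Proposition \ref{prop:periodic}(2). So $U_S\cap E_S=0$. An invariant subbundle is the sum of its intersections with the Oseledets spaces, and hence $U_S\subset F_S$ almost everywhere.

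Finally, $U_S(x)$ depends only on $x^-$. By the product structure, $U_S(x)\subset V(x^-)$ almost everywhere.
\end{proof}

A vector outside $V(a)$ is fast for a set of futures of positive measure. We now show that this set has full measure, uniformly in the vector. Let
\[
\sigma_\delta(a)=\sup\Big\{\mu_a\{b:\dist(u,F_S([a,b]))<\delta\}\ :\ u\perp V(a),\ |u|=1\Big\}.
\]

\begin{lemma}\label{lem:zeroone}
For almost every $a$, $\sigma_\delta(a)\to0$ as $\delta\to0$.
\end{lemma}

\begin{proof}
Let $\sigma(a)$ be the limit. Taking an accumulation point of almost maximizing vectors, we find a unit vector $u\perp V(a)$ with $\mu_a\{u\in F_S\}\ge\sigma(a)$. Since $u\notin V(a)$ and $\mu_a$ is equivalent to $\mu^+$ on $\{b_0=a_0\}$, we get $\sigma(a)<1$. On the other hand, $\mu_a\{u\in F_S\}\le\sigma(a)$ for every $u\notin V(a)$.

Fix a typical $a$ and any $u\notin V(a)$. Let $x=[a,b]$, with $b$ distributed according to $\mu_a$, and put $a^n=(f^nx)^-$. By Lemma \ref{lem:kernel} and \eqref{eq:invariant}, $A_S^n(x)u\notin V(a^n)$ almost surely. Therefore
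\[
\mu_a\big(u\in F_S\mid b_1,\dots,b_n\big)=\mu_{a^n}\{A_S^n(x)u\in F_S\}\le\sigma(a^n).
\]
By recurrence, $\liminf_n\sigma(a^n)<1$ almost surely. By the martingale convergence theorem, the left side converges to the indicator function of $\{u\in F_S\}$. So this event is null. As $u\notin V(a)$ was arbitrary, $\sigma(a)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key} for $Z=\{0\}$]
Assume \eqref{eq:normal}, so that $\nu_S(x,u(x))\le C_S$. We discard three sets of measure at most $\eps/3$, and the points where $u=0$.

First, by Lemma \ref{lem:zeroone} there is $\delta>0$, independent of $u$, such that $\dist(u(x),F_S(x))\ge\delta$ outside the first set. Second, all exponents of the quotient cocycle on $(\C^d\otimes W)/F_S$ equal $\lambda$. So for $n\ge n_0$ and $x$ outside the second set,
\[
\dist\big(A_S^n(x)v,F_S(f^nx)\big)\ge e^{(\lambda-\eps/2)n}\dist(v,F_S(x))\quad\text{for all }v .
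\]
Third, $\nu_S(y,\cdot)$ is a seminorm whose kernel lies in $F_S(y)$. So there is $\delta'>0$ such that $\nu_S(y,v)\ge\delta'\dist(v,F_S(y))$ for all $v$ and all $y$ outside a set of measure $\eps/3$. We require this of $y=f^nx$.

The left side of \eqref{eq:key} is then at least $\delta\delta'e^{(\lambda-\eps/2)n}$. This exceeds $C_Se^{(\lambda-\eps)n}$ if $n_0$ is large.
\end{proof}

\section{Case 2: $Z$ has positive dimension}\label{sec:case2}

Assume that Proposition \ref{prop:key} holds for all germs of dimension less than $\dim Z$ and all nilpotent tuples. A germ has finitely many irreducible components, so we may assume that $Z$ is irreducible. Fix $S$ and $\eps\in(0,1)$, and abbreviate
\[
\mathbf A_t=A_{t+S},\qquad \boldsymbol\nu_t=\nu_{t+S},\qquad \|u\|_{t,x}=\dist(u,U_{t+S}(x)).
\]
By \eqref{eq:cauchy} and \eqref{eq:invariant}, for almost every $x$ and all $u$,
\begin{equation}\label{eq:lower}
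\|\mathbf A_t(x)u\|_{t,fx}\ge C_S^{-1}e^{-K(x_0)}\|u\|_{t,x}.
\end{equation}

\subsection{A \L{}ojasiewicz inequality for the seminorm}
We use the following facts from local analytic geometry \cite{Loj}.
\begin{itemize}
\item The ring $\cO_Z$ of germs at $0$ of holomorphic functions restricted to $Z$ is a Noetherian local ring. If $\mathfrak m$ is its maximal ideal, every ideal satisfies $I=\bigcap_k(I+\mathfrak m^k)$.
\item $Z$ has arbitrarily small representatives with connected regular part. A holomorphic function on one of them that vanishes near $0$ vanishes identically.
\item If holomorphic functions $g_1,\dots,g_s$ have common zero set $X\ni0$, then $\max_i|g_i(t)|\ge c\dist(t,X)^{\kappa_0}$ near $0$, for some $c,\kappa_0>0$.
\end{itemize}

\begin{lemma}\label{lem:loj}
There are an analytic germ $Z'$ with $0\in Z'\subsetneq Z$, a number $\kappa>0$ and a set $\Omega$ with $\mu(\Omega)\ge1-\eps$ such that
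\[
\boldsymbol\nu_t(x,u)\ge\dist(t,Z')^\kappa\,\|u\|_{t,x}
\]
for all $t\in Z\setminus Z'$ close enough to $0$, all $x\in\Omega$ and all $u$.
\end{lemma}

\begin{proof}
Form the infinite matrix whose rows are the rows of all the matrices $c^w_{t+S}(x)$. Let $I_j(x)\subset\cO_Z$ be the ideal generated by its $j\times j$ minors. Since $\mathbf A_t(x)^{-1}$ is holomorphic in $t$, \eqref{eq:pullback} and the Cauchy--Binet formula give
\[
I_j(fx)\subset I_j(x).
\]
The image of $I_j(x)$ in the finite-dimensional space $\cO_Z/\mathfrak m^k$ depends measurably on $x$ and does not increase along orbits. Its dimension is thus constant almost everywhere. So the image is $f$-invariant, and by ergodicity it is constant almost everywhere. As this holds for all $k$, there is an ideal $I_j$ with $I_j(x)=I_j$ for almost every $x$.

Let $r$ be the largest integer with $I_r\ne0$. We have $r\geq1$ by Proposition \ref{prop:periodic}(2). The minors of order $r+1$ are holomorphic on $\frac12D$ and vanish on the germ $Z$. So they vanish on a fixed representative of $Z$. There the matrix has rank at most $r$, for almost every $x$.

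Let $g_1,\dots,g_s$ generate $I_r$, and let $Z'$ be the union of $\{0\}$ with their common zero set in $Z$. Then $Z'\neq Z$. The \L{}ojasiewicz inequality, applied to the $g_i$ and the equations of $Z$, gives
\[
\max_i|g_i(t)|\ge c\dist(t,Z')^{\kappa_0}\quad\text{for $t\in Z$ near }0 .
\]
(If some $g_i(0)\ne0$, this is trivial.)

Let $\Delta(t,x)$ be the supremum of the moduli of the minors of order $r$. For almost every $x$, each $g_i$ is a finite combination of these minors with coefficients in $\cO_Z$. So there is an integer $k$ such that
\[
\max_i|g_i(t)|\le k\,\Delta(t,x)\qquad\text{for all }t\in Z\text{ with }|t|<1/k .
\]
The sets of $x$ for which a given $k$ works are measurable and increase with $k$. Let $\Omega$ be one of them with measure at least $1-\eps$, less a null set.

For $x\in\Omega$ and $t\in Z\setminus Z'$ near $0$, the matrix has rank exactly $r$. Choose $r$ rows that contain a minor of modulus at least $\Delta(t,x)/2$. Their common kernel is $U_{t+S}(x)$. Their entries are bounded by $C_S$, so the least of their $r$ singular values is at least $c'\Delta(t,x)$. Thus $\boldsymbol\nu_t(x,u)\ge c''\dist(t,Z')^{\kappa_0}\|u\|_{t,x}$, with $c''>0$ independent of $t$ and $x$. The lemma follows with $\kappa=\kappa_0+1$.
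\end{proof}

Since $Z$ is irreducible, $\dim Z'<\dim Z$. The inductive hypothesis covers the parameters $t\in Z'$. For $t\in Z\setminus Z'$ put
\[
\ell=-\log\dist(t,Z'),\qquad M=(\kappa+1)/\eps .
\]
As $0\in Z'$, we have $\ell\to\infty$ when $t\to0$.

\subsection{Times of order $\ell$}

\begin{lemma}\label{lem:short}
There is $n_0$ such that the following holds for all $t\in Z\setminus Z'$ close enough to $0$, all $n$ with $n_0\le n\le3M\ell$, and all past fields $u$. Outside a set of measure at most $3\eps$,
\[
\boldsymbol\nu_t\big(f^nx,\mathbf A^n_t(x)u(x)\big)\ge e^{(\lambda-2\eps)n}\,\boldsymbol\nu_t(x,u(x)).
\]
\end{lemma}

\begin{proof}
Let $\bar K=\int K(x_0)\,d\mu$, and fix an integer
\[
N>\kappa+3M\big(\bar K/\eps+|\lambda|+1\big).
\]
Let $S'$ and $y(h)$ be given by Lemma \ref{lem:taylor} for this $N$, and put $\widetilde S=S\otimes I+I\otimes S'$. Let $n_0$ be given by the inductive hypothesis for $Z'$, $\widetilde S$ and $\eps$. We may assume that $e^{\eps n_0}\ge2$.

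Let $t'\in Z'$ be a point nearest to $t$ and let $h=t-t'$. Then $|h|=e^{-\ell}$ and $|t'|\le2|t|$. Assume \eqref{eq:normal} and consider the past field $\widetilde u=u\otimes y(h)$. Put $K_n(x)=\sum_{j=0}^{n-1}K(x_j)$. The covectors $c_t^w(f^nx)A_t^n(x)$ are bounded on $D$ by $e^{K_n(x)}$. Apply \eqref{eq:cauchy} and Lemma \ref{lem:taylor} to them and take the supremum over $w$. This gives, for every $n\ge0$,
\begin{equation}\label{eq:compare}
\left|\frac{\nu_{t'+\widetilde S}\big(f^nx,A^n_{t'+\widetilde S}(x)\widetilde u(x)\big)}{|y(h)|}-\boldsymbol\nu_t\big(f^nx,\mathbf A_t^n(x)u(x)\big)\right|\le Ce^{K_n(x)-N\ell},
\end{equation}
where $C$ depends only on $S$ and $N$.

Now let $n_0\le n\le3M\ell$. Each of the following fails on a set of measure at most $\eps$:
\begin{itemize}
\item inequality \eqref{eq:key} for $t'$, $\widetilde S$ and $\widetilde u$;
\item $K_n(x)\le n\bar K/\eps$;
\item $x\in\Omega$.
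\end{itemize}
Suppose that all three hold and that $u(x)\ne0$. Using \eqref{eq:compare} at the times $0$ and $n$, we get
\[
\boldsymbol\nu_t(f^nx,\mathbf A_t^nu)\ge e^{(\lambda-\eps)n}\big(\boldsymbol\nu_t(x,u)-Ce^{-N\ell}\big)-Ce^{(3M\bar K/\eps-N)\ell}.
\]
By Lemma \ref{lem:loj}, $\boldsymbol\nu_t(x,u)\ge e^{-\kappa\ell}$. Also $e^{(\lambda-\eps)n}\ge e^{-3M(|\lambda|+1)\ell}$. By the choice of $N$, when $\ell$ is large the right side is at least $\frac12e^{(\lambda-\eps)n}\boldsymbol\nu_t(x,u)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}
It remains to treat $n>3M\ell$. Take $t\in Z\setminus Z'$ so close to $0$ that $M\ell\ge n_0$ and $e^\ell\ge C_S$. Cut $[0,n)$ into blocks of integer lengths between $M\ell$ and $3M\ell$. Write $u_j=\mathbf A_t^j(x)u(x)$ and $\|u_j\|=\|u_j\|_{t,f^jx}$. As a function of $f^jx$, the vector $u_j$ is a past field.

Consider a block $[j,j+k)$. Apply Lemma \ref{lem:short} to $u_j$, Lemma \ref{lem:loj} at $f^jx$, and \eqref{eq:upper} at $f^{j+k}x$. Outside a set of measure at most $4\eps$, we obtain
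\[
\|u_{j+k}\|\ge C_S^{-1}e^{(\lambda-2\eps)k}e^{-\kappa\ell}\|u_j\|\ge e^{(\lambda-3\eps)k}\|u_j\| ,
\]
because $\eps k\ge(\kappa+1)\ell$.

Define the \emph{loss} of the block as the least $\mathcal L\ge0$ such that
\[
\|u_{j+k}\|\ge e^{(\lambda-3\eps)k-\mathcal L}\|u_j\|.
\]
It vanishes outside a set of measure $4\eps$. By \eqref{eq:lower}, it is almost surely at most $\sum_{i=j}^{j+k-1}\psi(f^ix)$, where $\psi(x)=K(x_0)+\log C_S+|\lambda|$. Hence $\int\mathcal L\,d\mu\le k\zeta^2$, where $\zeta>0$ is defined by
\[
\zeta^2=\eps+\sup\Big\{\int_E\psi\,d\mu:\mu(E)\le4\eps\Big\}.
\]
By Markov's inequality, the losses of all the blocks add up to at most $\zeta n$ outside a set of measure $\zeta$. If in addition $f^nx\in\Omega$, then Lemma \ref{lem:loj} and \eqref{eq:upper} give
\[
\boldsymbol\nu_t(f^nx,u_n)\ge e^{-\kappa\ell}e^{(\lambda-3\eps-\zeta)n}\,C_S^{-1}\boldsymbol\nu_t(x,u)\ge e^{(\lambda-4\eps-\zeta)n}\,\boldsymbol\nu_t(x,u).
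\]

Together with Lemma \ref{lem:short} and the inductive hypothesis on $Z'$, this proves \eqref{eq:key} for all $t\in Z$ near $0$ and all large $n$, with $4\eps+\zeta$ in place of $\eps$. The function $\psi$ is integrable and does not depend on $\eps$, so $\zeta\to0$ as $\eps\to0$. This completes the induction. Proposition \ref{prop:key} and Theorem \ref{mainthm} follow. \qed

\begin{thebibliography}{99}

\bibitem{AEV} A. Avila, A. Eskin and M. Viana, \emph{Continuity of the Lyapunov exponents of random matrix products}, arXiv:2305.06009.

\bibitem{BBB} L. Backes, A. Brown and C. Butler, \emph{Continuity of Lyapunov exponents for cocycles with invariant holonomies}, J. Mod. Dyn. 12 (2018), 223--260.

\bibitem{BP} L. Barreira and Ya. Pesin, \emph{Nonuniform hyperbolicity}, Cambridge University Press, 2007.

\bibitem{Bar} P. G. Barrientos, \emph{Pointwise H\"older continuity of Lyapunov exponents of random matrix products}, arXiv:2610.12698.

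\bibitem{Boc} J. Bochi, \emph{Genericity of zero Lyapunov exponents}, Ergodic Theory Dynam. Systems 22 (2002).

\bibitem{BocV} C. Bocker-Neto and M. Viana, \emph{Continuity of Lyapunov exponents for random two-dimensional matrices}, Ergodic Theory Dynam. Systems 37 (2017).

\bibitem{BEW} C. Bonatti, A. Eskin and A. Wilkinson, \emph{Projective cocycles over $SL(2,\R)$ actions: measures invariant under the upper triangular group}, Ast\'erisque 415 (2020).

\bibitem{BV} C. Bonatti and M. Viana, \emph{Lyapunov exponents with multiplicity 1 for deterministic products of matrices}, Ergodic Theory Dynam. Systems 24 (2004).

\bibitem{Bow} R. Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.

\bibitem{But} C. Butler, \emph{Discontinuity of Lyapunov exponents near fiber bunched cocycles}, Ergodic Theory Dynam. Systems 38 (2018).

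\bibitem{DKP} P. Duarte, S. Klein and M. Poletti, \emph{H\"older continuity of the Lyapunov exponents of linear cocycles over hyperbolic maps}, arXiv:2110.10265.

\bibitem{EH} C. Earle and R. Hamilton, \emph{A fixed point theorem for holomorphic mappings}, Proc. Sympos. Pure Math. 16, Amer. Math. Soc., 1970.

\bibitem{FM} C. Freijo and K. Marin, \emph{Continuity of Lyapunov exponents for non-uniformly fiber-bunched cocycles}, arXiv:1910.14102.

\bibitem{FK} H. Furstenberg and Y. Kifer, \emph{Random matrix products and measures on projective spaces}, Israel J. Math. 46 (1983).

\bibitem{Hen} H. Hennion, \emph{Loi des grands nombres et perturbations pour des produits r\'eductibles de matrices al\'eatoires ind\'ependantes}, Z. Wahrsch. Verw. Gebiete 67 (1984).

\bibitem{Joh} R. Johnson, \emph{Lyapounov numbers for the almost periodic Schr\"odinger equation}, Illinois J. Math. 28 (1984).

\bibitem{Kal} B. Kalinin, \emph{Liv\v{s}ic theorem for matrix cocycles}, Ann. of Math. 173 (2011).

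\bibitem{LY} F. Ledrappier and L.-S. Young, \emph{Stability of Lyapunov exponents}, Ergodic Theory Dynam. Systems 11 (1991).

\bibitem{Loj} S. \L{}ojasiewicz, \emph{Introduction to complex analytic geometry}, Birkh\"auser, 1991.

\bibitem{MV} E. Malheiro and M. Viana, \emph{Lyapunov exponents of linear cocycles over Markov shifts}, arXiv:1410.1411.

\bibitem{Rue} D. Ruelle, \emph{Ergodic theory of differentiable dynamical systems}, Publ. Math. IH\'ES 50 (1979).

\bibitem{V1} M. Viana, \emph{Almost all cocycles over any hyperbolic system have nonvanishing Lyapunov exponents}, Ann. of Math. 167 (2008).

\bibitem{V2} M. Viana, \emph{Lectures on Lyapunov exponents}, Cambridge University Press, 2014.

\bibitem{VY} M. Viana and J. Yang, \emph{Continuity of Lyapunov exponents in the $C^0$ topology}, Israel J. Math. 229 (2019).

\bibitem{Y1} L.-S. Young, \emph{Statistical properties of dynamical systems with some hyperbolicity}, Ann. of Math. 147 (1998).

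\bibitem{Y2} L.-S. Young, \emph{Recurrence times and rates of mixing}, Israel J. Math. 110 (1999).

\end{thebibliography}

\end{document}
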